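# Euclidean bands and the Dirichlet problem at infinity for harmonic maps of $\mathbb H^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** "A Euclidean band should count for the conformal structure of a spacelike surface, and not for the image of its Gauss map."

We use this principle, which has an analogue in the Wick rotation of Benedetti and Bonsante, to solve the Dirichlet problem at infinity for harmonic maps of the hyperbolic plane. A continuous map of the circle has a harmonic extension if and only if it is not constant. Every homeomorphism extends to a harmonic diffeomorphism, and the Hopf differentials of these extensions are dense. By Wick rotation, every orientation preserving homeomorphism of the circle is also the boundary map of a grafting.

*Keywords: harmonic map, flat regular domain, Gauss map, Wick rotation, bending.*

## 1. Introduction

Every continuous function on the circle extends to a harmonic function on the disc $\mathbb D$. The *Dirichlet problem at infinity* asks the same for maps to the hyperbolic plane. Given a continuous $f:S^1\to\partial\mathbb H^2$, is there a harmonic map $\mathbb D\to\mathbb H^2$ that extends continuously by $f$? The boundary values lie at infinite distance, so approximate solutions may drift away.

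**Earlier work.** Li and Tam [LT] solved the problem for $C^1$ data with nowhere vanishing derivative, and showed that solutions need not be unique. Shi, Tam and Wan [STW] allowed certain singular sets. Marković [Ma] proved Schoen's conjecture: a quasisymmetric homeomorphism has a quasiconformal harmonic extension. Benoist and Hulin [BH] treated all quasi-isometric maps between rank one symmetric spaces. All these theorems require quantitative control of $f$, and we know of no earlier solution for continuous data, or even for arbitrary homeomorphisms.

**Theorem 1.1.** *A continuous map $f:S^1\to\partial\mathbb H^2$ is the boundary value of a harmonic map $\mathbb D\to\mathbb H^2$ if and only if it is not constant.*

Call $f$ *monotone* if it is continuous, of degree one, and has a non-decreasing lift. Orientation preserving homeomorphisms are examples.

**Theorem 1.2.** *Every monotone $f$ is the boundary value of a harmonic diffeomorphism of $\mathbb D$ onto $\mathbb H^2$. For each $f$, the Hopf differentials of such diffeomorphisms are dense among holomorphic quadratic differentials on $\mathbb D$, for locally uniform convergence.*

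**Bands.** In [BB1], a measured geodesic lamination $\lambda$ of $\mathbb H^2$ encodes a flat spacetime $\mathcal U_\lambda$. On the level surface $\mathcal U_\lambda(1)$ of its cosmological time, a weighted leaf becomes a Euclidean band, which the Gauss map collapses back to the leaf. This has two consequences.

1. Bands can change the conformal structure while the Gauss image stays in place.
2. The bending cocycle, which jumps on $\mathbb H^2$, can be absorbed in the bands. This is what makes the Wick rotation possible.

Both facts have analogues on constant mean curvature surfaces, whose Gauss maps are harmonic. The first lets us slide boundary values along the circle at no cost in the interior. The second lets us carry a fold along with them.

**Wick rotation.** The Wick rotation turns $\mathcal U_\lambda(1)$ into the projective boundary of a hyperbolic 3-manifold, and the Gauss map into the retraction onto its pleated boundary. Read backwards, it produces laminations from Schwarzian derivatives. So our construction applies to the level surfaces too.

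**Theorem 1.3.** *For every monotone $f$ there are $\lambda\in\mathcal{ML}(\mathbb H^2)$ and a conformal identification of $\mathcal U_\lambda(1)$ with $\mathbb D$ for which the Gauss map has boundary value $f$. The Schwarzian derivatives of the resulting projective structures are dense.*

This is a grafting counterpart of the existence part of Thurston's earthquake theorem [Th]. On closed surfaces the analogous problems have unique solutions [DuW, Sc].

**Sources of the method.** The behaviour of harmonic maps with large Hopf differential goes back to Wolf and Minsky [Wo, Mi], and Dumas [Du] studied the projective analogue. Our bands come from a classical function of Mittag-Leffler type [PS]. Constructing surfaces by Runge approximation is an idea of Jorge and Xavier [JX], and Collin and Rosenberg [CR] obtained harmonic diffeomorphisms by successive modifications near infinity. Lemma 5.1 is a variant of the existence criterion of Ding and Wang [DiW].

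**$\mathbb H^2$ and beyond.** We use that the source is a Riemann surface and that the ideal boundary of the target is a circle. We make no claim in higher dimensions.

## 2. Gauss maps

We use the disc model of $\mathbb H^2$. Uniform convergence on subsets of $\overline{\mathbb D}$ refers to the Euclidean distance of this model. Hyperbolic distances are denoted by $d$, and $\rho$ is the hyperbolic density of $\mathbb D$. A quadratic differential is *polynomial* if it has the form $p(z)dz^2$ on $\mathbb D$.

We use three standard facts [CDP], all with uniform constants.

- A quasi-geodesic stays near a geodesic.
- A path that is a quasi-geodesic on all subintervals of a large enough fixed length is a quasi-geodesic.
- So is a broken geodesic with bounded Gromov products at the corners and long enough inner sides.

To a holomorphic quadratic differential $\varphi$ on $\mathbb D$ we attach two types of Gauss map $G:\mathbb D\to\mathbb H^2$. Each is unique up to orientation preserving isometries of $\mathbb H^2$.

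**Harmonic type.** By [Wa, WA], the equation
$$\Delta w=e^{2w}-|\varphi|^2e^{-2w}$$
has a unique solution for which $e^{2w}|dz|^2$ is complete and $e^{2w}\ge|\varphi|$. It satisfies $e^w\ge\rho$. This metric is induced on a constant mean curvature surface in Minkowski space, whose Gauss map $G$ is a harmonic embedding with Hopf differential $\varphi$. The pull-back of the hyperbolic metric by $G$ is
$$\varphi+\bar\varphi+\big(e^{2w}+|\varphi|^2e^{-2w}\big)|dz|^2. \tag{1}$$
If $|\varphi|/\rho^2$ is bounded, $G$ is a bi-Lipschitz diffeomorphism onto $\mathbb H^2$. It then extends to a bi-Hölder homeomorphism of closed discs.

**Cosmological type.** Give $\mathbb D$ the projective structure whose developing map has Schwarzian $-2\varphi$. By [KP] and the Wick rotation [BB1, BB2], it is isomorphic to the level surface $\mathcal U(1)$ of a flat regular domain, unique up to isometry. Let $G$ be the Gauss map of this surface. We recall the following from these papers.

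- Among the round discs containing a point $z$, a unique one $\Delta_z$ has least hyperbolic density at $z$. This density defines the Thurston metric. It is at least $\rho$, and it is the induced metric of $\mathcal U(1)$.
- $G$ is 1-Lipschitz for this metric. Its image is convex, and inverse images of segments are connected.
- Let $\beta(z)\in\mathbb H^3$ be the orthogonal projection of the developed image of $z$ to the plane spanned by the developed image of $\Delta_z$. Then $\beta$ is $G$ followed by the bending map, which is 1-Lipschitz.
- If $G$ is onto, the domain is $\mathcal U_\lambda$ for some $\lambda\in\mathcal{ML}(\mathbb H^2)$. The mass of the leaves separating $G(x)$ from $G(y)$ is at most the Thurston distance from $x$ to $y$.
- The surface $\mathcal U_\lambda(1)$, with its metric, Gauss map and developing map, depends continuously on $\lambda$ on compact sets.

**Proposition 2.1.** *There are universal constants $C,R$ such that a Gauss map $G$, of either type, of a polynomial differential $\varphi$ has the following properties.*

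**(G1)** *Inverse images of convex sets are connected.*

**(G2)** *If $|\varphi|\le M|d\omega|^2$ on a disc of radius $r$ in a conformal coordinate $\omega$, then $|dG|\le C(\sqrt M+1/r)|d\omega|$ at its centre.*

**(G3)** *The path $G\circ c$ is a $(C,C)$-quasi-geodesic in each of these cases:*

- *(a) $c$ is a hyperbolic geodesic arc, and $|\varphi|\le\rho^2/R$ on its hyperbolic $R$-neighbourhood;*
- *(b) $c$ is a graph of slope at most $1$ in a conformal coordinate $\omega$, parametrized by $\operatorname{Re}\omega$, and $|\varphi/d\omega^2-1|\le1/R$ on its Euclidean $R$-neighbourhood.*

**(G4)** *$G$ is onto, and extends continuously to $\overline{\mathbb D}$ by an orientation preserving homeomorphism of circles.*

**(G5)** *Let polynomial differentials $\varphi_k$ converge locally uniformly to a holomorphic $\psi$. If their Gauss maps converge locally uniformly to a proper map, the limit is a Gauss map of $\psi$ and is onto.*

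*Proof.* Property (G1) follows from the facts recalled above. Given (G2), property (G3) reduces to the following claim: for each $\ell$, if $R$ is large then
$$d(Gc(s),Gc(t))\ge|s-t|-1\qquad\text{for }|s-t|\le\ell .$$
We check this by letting $R\to\infty$, recentring at $c(s)$, and identifying the limit.

*Harmonic type.* Property (G4) was recalled above. Let $B\Subset\mathbb D$ be a conformal disc with hyperbolic density $\rho_B$, and put $m=\sup_B|\varphi|/\rho_B^2$. The function $\frac12\log((1+m)\rho_B^2)$ is a supersolution that blows up on $\partial B$. Hence
$$\max(\rho^2,|\varphi|)\le e^{2w}\le(1+m)\rho_B^2 . \tag{2}$$
In the situation of (G2) this gives $e^{2w}\le M+4/r^2$ at the centre, and $|dG|\le2e^w$.

As $R\to\infty$, (2) shows that the metric (1) tends to the hyperbolic metric in case (a), and to $4(d\operatorname{Re}\omega)^2$ in case (b). A limiting harmonic map is therefore an isometry, or a geodesic parametrized by $2\operatorname{Re}\omega$. This proves (G3).

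In (G5), the solutions $w_k$ are locally bounded by (2). Any limit solves the equation and satisfies $e^{2w}\ge\max(\rho^2,|\psi|)$, so it is the complete solution. Thus the limit map is a Gauss map of $\psi$. A proper embedding is onto.

*Cosmological type.* In (G2), the Kraus–Nehari bound shows that the Schwarzian of the developing map in the coordinate $\omega$ is $O(M+r^{-2})$ on the disc of radius $r/2$. Nehari's univalence criterion and Koebe's theorem then give a round disc of density $O(\sqrt M+1/r)$ at the centre. This proves (G2).

As $R\to\infty$, the normalized developing maps tend to the identity of $\mathbb D$ in case (a), and to $e^{2\omega}$ on $\mathbb C$ in case (b). In (G5) they tend to a developing map for $\psi$. In all three cases a limit of the discs $\Delta_z$ is a round disc of the limit structure. On $\mathbb D$ this is Montel's theorem. For $e^{2\omega}$, the developed limit disc contains neither $0$ nor $\infty$, since a small loop around these points does not lift to a loop.

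Conversely, each relatively compact round disc of the limit structure is a limit of round discs. By uniqueness of the minimizer, the discs $\Delta_z$ converge. So the Thurston metrics and the maps $\beta$ converge locally uniformly. The limit of $\beta$ is an isometric embedding in case (a), and a geodesic parametrized by $2\operatorname{Re}\omega$ in case (b). Since $d(Gx,Gy)\ge d(\beta x,\beta y)$, we get (G3).

For polynomial $\varphi$, the ratio $|\varphi|/\rho^2$ tends to $0$ at $S^1$. So $G$ is Lipschitz, and sends geodesic arcs outside a compact set to uniform quasi-geodesics. It follows that $G$ extends continuously and is locally injective on $S^1$. Its fibre over an ideal point is a nested intersection of closures of inverse images of half-planes, hence connected. So the boundary map is a homeomorphism, and the convex image of $G$ is all of $\mathbb H^2$. This is (G4).

In (G5), properness and (G1) show that the inverse images of a given ball eventually lie in a fixed compact set. So the laminations $\lambda_k$ have locally bounded mass, and a subsequence tends to some $\lambda\in\mathcal{ML}(\mathbb H^2)$. The identifications $\mathbb D\to\mathcal U_{\lambda_k}(1)$ are projective isometries. A subsequence converges to a projective isometry onto $\mathcal U_\lambda(1)$, which carries the limit map to the Gauss map. ∎

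## 3. Sliding along a band

**Proposition 3.1.** *Let $G$ be a Gauss map of a polynomial differential $\varphi$, and let $I\subset S^1$ be a closed arc with endpoints $a\ne b$. There are polynomial differentials $\varphi_T$, with Gauss maps $G_T$ of the same type, such that as $T\to\infty$:*

1. *$\varphi_T\to\varphi$ locally uniformly in $\mathbb D$;*
2. *$G_T\to G$ locally uniformly in $\overline{\mathbb D}\setminus I$;*
3. *$G_T(b)\to G(a)$.*

The idea is to insert a band that starts near $a$, follows $I$ and ends at $b$. It is very thin in the disc, but wide in the induced metric. Its image prolongs the ray that was heading for $G(a)$.

**The differential.** Identify $\mathbb D$ with the upper half-plane so that $a=0$, $b=1$ and $I=[0,1]$. The case $I=[-1,0]$ is symmetric. Put $o=i$ and
$$\zeta=Tz,\qquad F(\zeta)=\exp(e^\zeta).$$
Let $\Pi_T$ be the rectangle $0<\operatorname{Re}\zeta<T+2$, $|\operatorname{Im}\zeta|<\pi$. Let $S_T$ be its right side, oriented upwards, and set
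$$E_T(\zeta)=\frac1{2\pi i}\int_{S_T}\frac{F(\xi)\,d\xi}{\xi-\zeta}.$$
By Cauchy's formula, $E_T-F\mathbf 1_{\Pi_T}$ is minus the integral over the other three sides. Within distance $1$ of these sides, $|F(\xi)|\le C\exp(-e^{\operatorname{Re}\xi}/2)$. If $\zeta$ is close to them, we push the contour slightly away from it. We obtain
$$|E_T'-F'\mathbf 1_{\Pi_T}|\le C(1+|\zeta|)^{-2}$$
at distance at least $1$ from $S_T$, with $C$ independent of $T$.

Let $K_T$ be the closed half-plane, including $\infty$, minus the open $1$-neighbourhood of $S_T$ in the coordinate $\zeta$. Its complement in the sphere is connected, and $(dE_T)^2$ is holomorphic near it. By Runge's theorem there is a polynomial differential $\varphi_T$ with
$$|\varphi_T-\varphi-(dE_T)^2|\le T^{-1}(1+|z|)^{-4}|dz|^2\quad\text{on }K_T .$$
In particular,
$$|\varphi_T-\varphi|\le C\frac{|d\zeta|^2}{(1+|\zeta|)^4}+\frac{|dz|^2}{T(1+|z|)^4}\quad\text{on }K_T\setminus\Pi_T, \tag{3}$$
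which gives assertion 1.

**Coordinates on the band.** Put $\omega=F(\zeta)$ and $\Theta=\exp(e^T)$, so that $b$ is the point $\omega=\Theta$. For large $T$, the map $\zeta=\log\log\omega$ embeds the half-annulus $3\le|\omega|\le2\Theta$, $\operatorname{Im}\omega\ge0$ in $\Pi_T\cap K_T$. There $|F'|\ge|\omega|$, so
$$\varphi_T=\big(1+O(|\omega|^{-1})\big)\,d\omega^2 . \tag{4}$$
Write $\theta=\arg\omega$ and $\alpha=\arg\log\omega$. The hyperbolic density in this coordinate satisfies
$$\rho\operatorname{Im}\omega=\frac{\sin\theta}{\theta}\,\frac{\sin\alpha}{\alpha}\in[\tfrac12,1]\qquad\text{for }\theta\le\pi/2. \tag{5}$$

**The path.** Fix a large $L$, independent of $T$. Consider three arcs:

- $\gamma_1$, the vertical segment from $z=i/L$ down to $\zeta=iL$;
- $\gamma_2$, the graph $\operatorname{Im}\omega=\min(x,\Theta-x)$, where $x=\operatorname{Re}\omega\in[L,\Theta-L]$;
- $\gamma_3$, the last part of the geodesic $\operatorname{Re}z=1$, from the point where $|\omega-\Theta|=1/L$ down to $b$.

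Join $o$ to $\gamma_1$ and $\gamma_1$ to $\gamma_2$ by straight segments in $\zeta$. Join $\gamma_2$ to $\gamma_3$ by a straight segment in $\omega$. This gives a simple path $\Gamma_T$ from $o$ to $b$. Outside a shrinking neighbourhood of $I$ it coincides with the ray $[o,a)$.

**Lemma 3.2.** *The set $G_T(\Gamma_T)$ lies within a distance independent of $T$ from the ray $[G_T(o),G_T(b))$.*

*Proof.* By (3), (4) and (5), if $L$ is large then (G3a) applies to $\gamma_1$ and $\gamma_3$, and (G3b) applies to $\gamma_2$. By (G2), the three joining segments have images of bounded length. So, up to a bounded error, $G_T(\Gamma_T)$ is a broken geodesic with three sides, and the length of its middle side tends to infinity. It remains to bound the Gromov products at the two corners.

Fix $k$, and let $p\in\gamma_1$ be at distance $k$ from the lower end. The hyperbolic ball $B(p,k)$ lies in $\{\operatorname{Im}\zeta\ge L\}$, so it misses $\gamma_2$. For large $T$, (G3a) applies to all its radii. Thus its boundary is mapped at distance at least $k/C-C$ from $G_T(p)$. By (G1), the same bound holds for every point outside $B(p,k)$. Hence
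$$d\big(G_T(p),G_T(\gamma_2)\big)\ge k/C-C .$$
The point $G_T(p)$ lies near the first side, within distance $C(k+1)$ of the first corner. If the Gromov product there exceeded $C(k+1)$, thinness of triangles would bound the left-hand side independently of $k$. For a large fixed $k$ this is impossible.

At the second corner, take $p\in\gamma_3$ at distance $k$ from the upper end. The ball $B(p,k)$ lies in $\{|\omega-\Theta|\le2/L\}$, and the same argument applies. ∎

*Proof of Proposition 3.1.* Normalize $G_T(o)=G(o)$. The maps $G_T$ are locally equicontinuous by (G2), and every limit is proper by (3) and (G3a). By (G5), after composing with isometries, $G_T\to G$ locally uniformly in $\mathbb D$.

Let $x$ range over a compact subset of $S^1\setminus I$. By (3), property (G3a) applies to $[o,x)$ outside an initial segment of bounded length. So the images of these rays are uniform quasi-geodesics, and the convergence is uniform on their union. This gives assertion 2.

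Let $\eta$ be a limit of $G_T(b)$. By Lemma 3.2, all the points $G(iy)$ with $0<y\le1$ lie within a fixed distance of $[G(o),\eta)$. Letting $y\to0$ gives $\eta=G(a)$. ∎

## 4. Monotone boundary maps

In this section the type of Gauss map is fixed, and can be either one.

**Lemma 4.1.** *Let $G$ be a Gauss map of a polynomial differential $\varphi$. Let $\kappa$ be a homeomorphism of $\partial\mathbb H^2$ supported in a proper closed arc $\Lambda$, and put $J=G^{-1}(\Lambda)$. There are polynomial $\varphi_n\to\varphi$ whose Gauss maps $G_n$ tend to $G$ locally uniformly in $\overline{\mathbb D}\setminus J$, and to $\kappa\circ G$ uniformly on $S^1$.*

*If $H$ is a closed half-plane whose ideal arc contains $\Lambda$ in its interior, then $G$ and, for large $n$, $G_n$ send a fixed neighbourhood of $J$ into $\overline H$.*

*Proof.* Choose a fine finite set of points $\xi_i$ in the interior of $\Lambda$. The points $a_i=G^{-1}(\xi_i)$ and $b_i=(\kappa G)^{-1}(\xi_i)$ are equally ordered in $J$. So finitely many moves take the first tuple to the second, each sliding one point along an arc that contains no other point of the tuple.

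Apply Proposition 3.1 to each move, with $T$ large. The final map is as close as we like to $G$ on a given compact subset of $\overline{\mathbb D}\setminus\operatorname{int}J$, and its value at $b_i$ is as close as we like to $\xi_i$. By monotonicity it is close to $\kappa G$ on $S^1$. This proves the first assertion.

Take a thin neighbourhood $W$ of $J$. For large $n$, the frontier of $W$ in $\mathbb D$ is mapped into $H$. The set $G_n^{-1}(\mathbb H^2\setminus H)$ is connected, misses this frontier, and meets the exterior of $W$. So it misses $W$. ∎

*Proof of Theorems 1.2 and 1.3.* Suppose that $\kappa$ moves points by at most a small $\varepsilon$. Choose points of the circle with spacing between $5\varepsilon$ and $8\varepsilon$. Let $\kappa_1$ agree with $\kappa$ near these points and be supported within $2\varepsilon$ of them. Then each of $\kappa_1$ and $\kappa\kappa_1^{-1}$ is supported in disjoint closed arcs of length at most $10\varepsilon$.

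Apply Lemma 4.1 to these arcs in turn, using disjoint half-planes within each family. We obtain a Gauss map $G'$ of a polynomial differential, with
$$|G'-G|\le25\varepsilon\quad\text{on }\overline{\mathbb D}.$$
Moreover $G'$ is arbitrarily close to $\kappa G$ on $S^1$. On a given compact subset of $\mathbb D$, both the map and the differential change arbitrarily little.

Now start from any polynomial differential. A monotone $f$ is a uniform limit of orientation preserving homeomorphisms, and each of these is a finite product of homeomorphisms supported in proper arcs. So Lemma 4.1 gives $G_0$ with boundary values as close to $f$ as we wish. The step above then gives a sequence $G_n$ with
$$\sup_{S^1}|G_n-f|=O(2^{-n}),\qquad \sup_{\overline{\mathbb D}}|G_{n+1}-G_n|=O(2^{-n}).$$
On an exhaustion of $\mathbb D$ by compact sets, we make the changes of $\varphi_n$ summable, and those of $G_n$ summable in hyperbolic distance.

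The limit is continuous on $\overline{\mathbb D}$, equals $f$ on $S^1$, and maps $\mathbb D$ properly into $\mathbb H^2$. By (G5) it is a surjective Gauss map of $\lim\varphi_n$. This differential is as close as we wish to the initial one, and polynomial differentials are dense. ∎

## 5. Folding: from diffeomorphisms towards arbitrary maps

From now on all Gauss maps are of harmonic type. We bend them by piecewise isometries, and then correct the result to a harmonic map.

### 5.1 Patching

The distance between two harmonic maps to $\mathbb H^2$ is subharmonic [SY]. So is the distance from a harmonic map to a half-plane.

Fix a maximal $\frac1{200}$-separated set $\{z_k\}$ in $(\mathbb D,d)$, and put $B_k=B(z_k,\frac1{100})$. Fix a smooth partition of unity $\chi_k$ subordinate to these balls, with uniformly bounded hyperbolic gradients and Laplacians.

**Lemma 5.1.** *Let $u:\mathbb D\to\mathbb H^2$ be any map. Suppose that on each $B_k$ there is a harmonic map $v_k$ with $d(u,v_k)\le\varepsilon_k$, and that*
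$$Q(z)=\sum_k\varepsilon_ke^{-d(z,z_k)}<\infty .$$
*Then there is a harmonic map $U$ with $d(U,u)\le CQ$, where $C$ is universal.*

*Proof.* Normalize $\sum\chi_kv_k$ in the hyperboloid model. This gives a smooth map $\bar u$, and $d(\bar u,u)\le CQ$ because balls are convex. Let $U_r$ be the harmonic map on $\{|z|\le r\}$ that equals $\bar u$ on the boundary [Ha].

Put $\delta_k=d(U_r,v_k)$ and $\delta=\sum\chi_k\delta_k$. Since $\sum\chi_k=1$ and each $\delta_k$ is subharmonic, we have, as distributions,
$$\Delta\delta\ge\operatorname{div}V-s,\qquad V=2\sum(\delta_k-\delta)\nabla\chi_k,\quad s=\sum(\delta_k-\delta)\Delta\chi_k .$$
Both $|V|$ and $|s|$ are at most $C\sum\varepsilon_k\mathbf 1_{B_k}$. Extend them by zero to $\mathbb D$.

The Green function of $\mathbb D$ and its gradient are locally integrable, and are $O(e^{-d})$ at large distance. So the Green potential $\Psi$ solving $\Delta\Psi=\operatorname{div}V-s$ is continuous, and $|\Psi|\le CQ$.

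Now $\delta-\Psi$ is subharmonic and is at most $C'Q$ on $|z|=r$. The function $Q$ is superharmonic, because $\Delta e^{-d}=(1-\coth d)e^{-d}$. Hence $\delta-\Psi\le C'Q$ throughout, and $d(U_r,u)\le C''Q$. By the interior gradient estimate [Ch], a subsequence converges as $r\to1$. ∎

### 5.2 Foldings

**Definition 5.2.** A *folding* consists of:

- a Gauss map $h$ of a polynomial differential;
- cyclically ordered *marks* $b_0,\dots,b_{m-1}\in S^1$, with $m\ge2$;
- isometries $A_0,\dots,A_{m-1}$ of $\mathbb H^2$, of either orientation.

Writing $\eta_j=h(b_j)$, we require $A_{j-1}(\eta_j)=A_j(\eta_j)$ for all $j$, and
$$|A_{j-1}'(\eta_j)|=|A_j'(\eta_j)|\qquad\text{for }j\ne0. \tag{6}$$
Its *boundary map* $g$ equals $A_j\circ h$ on $[b_j,b_{j+1}]$.

Condition (6) says that there is bending but no shearing. We can always add a mark by repeating an isometry.

The rays from a point $o\in\mathbb D$ to the marks cut $\mathbb D$ into sectors. Let $u$ equal $A_j\circ h$ on the $j$-th sector. Then $u$ tends to $g$ at every point of $S^1$. Its jumps are bounded, since $h$ is bi-Lipschitz and $A_{j-1}^{-1}A_j$ fixes $\eta_j$. For the same reason, changing $o$ changes $u$ by a bounded amount.

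**Lemma 5.3.** *There is a unique harmonic map $U$ at bounded distance from $u$. It has boundary value $g$.*

*Proof.* In Lemma 5.1 we can take $\varepsilon_k$ bounded, and zero unless $B_k$ meets one of the rays. Then $Q$ is bounded. This gives existence, and the boundary value follows.

Let $U$ be any such map. On a sector, put $\delta=d(U,A_jh)$. Where $\delta>0$, let $\nu,\nu'$ be the components of $dU$ and $d(A_jh)$ normal to the geodesic joining the two images. The harmonic map equation $\Delta U=|dU|^2U$ in the hyperboloid model gives
$$\sinh\delta\;\Delta\delta=\cosh\delta\,(|\nu|^2+|\nu'|^2)-2\,\nu\cdot\nu' .$$
Hence $\Delta\delta\ge|\nu'|^2\tanh\delta\ge c\,\delta$ for some $c>0$, as $h$ is bi-Lipschitz and $\delta$ is bounded. Comparison with radial solutions on large balls shows that $\delta\to0$ far from the sides of the sector.

So the distance between two such maps is bounded and subharmonic, and tends to $0$ at all points of $S^1$ except possibly the marks. It therefore vanishes. ∎

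We call $U$ the harmonic map of the folding.

**Lemma 5.4.** *Let $X\subset S^1$ be closed, and let maps $u_n$ tend to $u$ uniformly on $K\cap\mathbb D$ for every compact $K\subset\overline{\mathbb D}\setminus X$. Let $U_n$ be harmonic maps, continuous on $\overline{\mathbb D}$, with*
$$\limsup_n\ \sup_{K\cap\mathbb D}d(U_n,u_n)\le C,$$
*where $C$ is independent of $K$. Then $U_n\to U$ locally uniformly in $\overline{\mathbb D}\setminus X$.*

*Proof.* In $\mathbb D$, every subsequence has a harmonic limit within distance $C$ of $u$, and this limit is $U$ by Lemma 5.3. Near $K\cap S^1$, the values of $u$ and $u_n$ are close to $\partial\mathbb H^2$. There, bounded hyperbolic distance means small Euclidean distance. ∎

### 5.3 Two moves

**Lemma 5.5 (moving a mark).** *Let $j\ne0$ and $b\in(b_{j-1},b_{j+1})$, and let $I$ be the subarc between $b_j$ and $b$. There are foldings with $b$ in place of $b_j$ whose harmonic maps tend to $U$ locally uniformly in $\overline{\mathbb D}\setminus I$. Their boundary maps take the same values at corresponding marks, and cover the same arcs between them.*

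*Proof.* Apply Proposition 3.1 to $h$ with $a=b_j$, and call the resulting maps $h_T$. The images $\eta_{i,T}$ of the new marks tend to $\eta_i$.

The isometries that send one given arc onto another, with prescribed endpoints, are parametrized by the modulus of the derivative at one endpoint. So we can choose $A_{0,T},A_{1,T},\dots$ successively, so that $A_{i,T}\to A_i$, the values at the marks are unchanged, and (6) holds.

Cut $\mathbb D$ along $\Gamma_T$ and the rays $[o,b_i)$, $i\ne j$. Let $u_T$ equal $A_{i,T}h_T$ on the $i$-th piece. For each $T$ this is at bounded distance from the map $u$ of the new folding. Also $u_T\to u$ away from $I$. By Lemmas 5.1, 5.3 and 5.4, it suffices to bound the function $Q$ of $u_T$ independently of $T$. Only balls that meet a cut contribute.

*Outside the wide part of the band.* Remove from the cuts the part of $\gamma_2$ where $\operatorname{Im}\omega\ge2L$. What remains is a bounded number of geodesic arcs and arcs of bounded length. Near it, $h_T$ is uniformly Lipschitz by (G2). The image of each cut stays near the ray to the corresponding $\eta_{i,T}$, by Section 3. So here the $\varepsilon_k$ are bounded, and so is their contribution to $Q$.

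*Inside the band.* Use upper half-plane coordinates $(X,Y)$ on the target, with $\eta_{j,T}=\infty$ and $h_T(o)=(0,1)$. By (6), the isometry $A_{j-1,T}^{-1}A_{j,T}$ has the form $(X,Y)\mapsto(\pm X+c_T,Y)$, with $c_T$ bounded. Hence
$$d(A_{j-1,T}h_T,A_{j,T}h_T)\le C\mu,\qquad \mu=\frac{|X|+1}{Y}\circ h_T .$$
By Lemma 3.2, $\mu$ is bounded at points whose image is within bounded distance of $h_T(\Gamma_T)$.

Take a point of $\gamma_2$ with $\operatorname{Im}\omega=r\ge2L$, and let $P$ be the Euclidean disc of radius $r/4$ around it. Write $\omega=x+iy$. By (2) and (4), $e^{2w}=1+O(1/r)$ within distance $r/2$ of the point. By (1),
$$|\partial_yh_T|^2=(e^w-|\varphi_T|e^{-w})^2+2(|\varphi_T|-\operatorname{Re}\varphi_T)=O(r^{-2}).$$
Each point of $P$ is joined to $\gamma_2$ by a vertical segment of length at most $r/2$, whose image thus has bounded length. So $\mu\le C$ on $P$.

The functions $X/Y$ and $1/Y$ are linear in the hyperboloid model. Therefore, in the coordinate $\omega$,
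$$\Delta\mu\ge|dh_T|^2\mu\ge4|\varphi_T|\,\mu\ge\mu .$$
Comparison with translates of $\cosh x+\cosh y$ gives $\mu\le Ce^{-r/12}$ on the concentric disc of radius $r/8$. By (5), this disc contains every $B_k$ through the point.

By (5) again, the part of $\gamma_2$ with $2^n\le r\le2^{n+1}$ has bounded hyperbolic length, so it meets a bounded number of balls. The sum of all the remaining $\varepsilon_k$ is therefore bounded. ∎

By a *loop* we mean a closed path in $\partial\mathbb H^2$ made of finitely many injective pieces.

**Lemma 5.6 (inserting a loop).** *Choose a mark $b_j$, one of its two sides, and a loop based at $g(b_j)$. There are foldings whose harmonic maps tend to $U$ locally uniformly in $\overline{\mathbb D}\setminus\{b_j\}$, with the following properties. They retain the old marks and their values. Their boundary maps traverse the loop on a small arc on the chosen side of $b_j$, and elsewhere cover the same arcs as $g$.*

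*Proof.* Say the chosen side faces $b_{j+1}$. Let $\eta^\tau$ be the point at distance $\tau$ from $\eta_j$ on this side. Replace $A_j$ by the isometry $A_j^\tau$ that sends $[\eta^\tau,\eta_{j+1}]$ onto $A_j[\eta_j,\eta_{j+1}]$, with unchanged value and derivative at $\eta_{j+1}$. Then $A_j^\tau\to A_j$ as $\tau\to0$.

Divide $[\eta_j,\eta^\tau]$ into equal parts, one for each piece of the loop. Prescribe the moduli of the derivatives at the division points: those required by (6) at the two ends, and $1$ elsewhere. Each part can be mapped onto its piece, with these derivatives, by two Möbius maps that join in a $C^1$ way. Indeed, identify both arcs with $[0,\infty]$, and let $k_0,k_1$ be the required slopes at $0$ and $\infty$. Take
$$x\mapsto\frac{k_0x}{1-cx}\ \text{ on }[0,1],\qquad c=1-\sqrt{k_0/k_1},$$
and continue affinely.

This defines a folding. The normalized matrices of the new isometries are bounded by a power of $1/\tau$, so these isometries move the origin by $O(\log\frac1\tau)$.

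Let $\sigma$ be the diameter of $h^{-1}[\eta_j,\eta^\tau]$. By Hölder continuity, $\sigma\log\frac1\tau\to0$. Let $W_\tau$ be the Euclidean $\sigma$-neighbourhood of $b_j$. Define $u_\tau$ by sectors as before, except that we use $A_j^\tau h$ on the parts of the new thin sectors outside $W_\tau$. For each $\tau$ this is a bounded change, and $u_\tau\to u$ away from $b_j$.

Outside $W_\tau$, the ray to $b_j$ stays within bounded distance of the ray to $h^{-1}(\eta^\tau)$. Near it, both $A_{j-1}h(z)$ and $A_j^\tau h(z)$ lie near the ray from the origin to $g(b_j)$, at distance $d(0,h(z))+O(1)$ from the origin. So the jumps outside $W_\tau$ are bounded.

The displacement of an isometry does not increase along a ray towards an ideal fixed point. So inside $W_\tau$ the jumps are $O(\log\frac1\tau)$, along a fixed number of rays. For a compact $K\subset\overline{\mathbb D}\setminus\{b_j\}$ and small $\tau$, we get
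$$Q\le C+C_K\,\sigma\log\tfrac1\tau\quad\text{on }K\cap\mathbb D .$$
For each $\tau$, $Q$ is bounded on all of $\mathbb D$. Lemmas 5.1, 5.3 and 5.4 now apply. ∎

### 5.4 Proof of Theorem 1.1

We use the following maximum principle. Let a harmonic map on a subdomain of $\mathbb D$ be continuous on its closure. If all its frontier values lie in an open half-plane or in the open ideal arc of that half-plane, then its image lies in the closed half-plane. Indeed, the distance to the half-plane is subharmonic and vanishes near the frontier. In particular, a constant $f$ has no harmonic extension.

Let $f$ be non-constant, and let $\varepsilon\le\frac1{10}$. Call a folding *$\varepsilon$-adapted* if $g=f$ at the marks and, between consecutive marks, $f$ and $g$ take values in a common arc of length at most $\varepsilon$.

**Partitions.** Consider the circle, or an arc at whose endpoints $f$ has different values. It has a partition on whose parts $f$ oscillates as little as we like, and whose consecutive points have different values. To see this, take a fine partition on which $f$ is not constant. Keep one point from each maximal block of consecutive points with equal values, retaining the endpoints in the case of an arc. The bound on the oscillation at most triples.

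Such a partition of the circle gives a first adapted folding. Take $h$ to be the identity, and choose the $A_j$ successively as in Lemma 5.5.

**Refining one arc.** Take an $\varepsilon$-adapted folding, a number $\varepsilon'<\varepsilon$, and an arc $J$ between consecutive marks. Regard $f$ and $g$ on $J$ as real valued, say with end values $y<y'$. Take a partition of $J$ as above with oscillation at most $\varepsilon'$, and let $q$ be the piecewise linear interpolant of $f$.

The function
$$M(t)=\min\big(y',\ \max_{s\le t}q(s)\big)$$
has finitely many intervals of constancy. At the ends of each of them $q=M$, so $q$ traces a loop there. Elsewhere $q=M$ is strictly increasing. Thus, up to reparametrization, $q$ is $g|_J$ with finitely many loops inserted.

Mark the base points of these loops, and insert the loops inside $J$ by Lemma 5.6. The boundary map on $J$ is now a reparametrization of $q$. Add marks at the points that correspond to the partition points.

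Each interior mark now corresponds to a parameter $t$ of $q$, and we assign it a destination. If $t$ is a partition point, the destination is $t$. If $t$ lies between partition points $x<x'$, it is the first point of $(x,x')$ where $f$ equals $q(t)$. The destinations are ordered like the marks. So finitely many applications of Lemma 5.5 bring all interior marks to their destinations. The mark $b_0$ is never moved.

The new folding is $\varepsilon'$-adapted on $J$. Outside $J$ its marks, their values and the arcs covered are unchanged.

**Size of the change.** Let $W$ be a thin open neighbourhood of $J$ in $\overline{\mathbb D}$. The new harmonic map $U'$ can be made as close as we like to $U$ outside $W$. On $\overline W\cap S^1$, both maps take values in one arc of length $3\varepsilon$ containing $g(J)$. On the rest of the frontier of $W$, both are close to $g(J)$.

By the maximum principle, $U(W)$ and $U'(W)$ lie in one closed half-plane of Euclidean diameter at most $4\varepsilon$. So $|U'-U|\le4\varepsilon$ on $W$.

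**Conclusion.** Refine all the arcs in turn. Choose the neighbourhoods $W$ so that they avoid a given compact subset of $\mathbb D$, and so that no point lies in more than two of them. We get an $\varepsilon'$-adapted folding whose harmonic map is within $9\varepsilon$ of $U$ on $\overline{\mathbb D}$, and arbitrarily close to $U$ on the compact set.

Put $\varepsilon_n=2^{-n}/10$. By induction we obtain $\varepsilon_n$-adapted foldings whose harmonic maps satisfy
$$\sup_{\overline{\mathbb D}}|U_{n+1}-U_n|\le9\varepsilon_n,\qquad \sup_{|z|\le1-1/n}d(U_{n+1},U_n)\le2^{-n}.$$
By the first estimate, the limit is continuous on $\overline{\mathbb D}$, and by adaptedness it equals $f$ on $S^1$. By the second, it maps $\mathbb D$ into $\mathbb H^2$ and is harmonic. ∎
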